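\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\KMW}{\mathbf{K}^{MW}}
\newcommand{\KM}{\mathbf{K}^{M}}
\newcommand{\tX}{\widetilde{X}}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Motivic vector bundles on threefolds are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quasi-projective variety of dimension at most 3 over an infinite perfect field of characteristic not 2. We prove that every vector bundle on a Jouanolou device of $X$ is pulled back from $X$. In other words, every motivic vector bundle on $X$ is algebraic. Over these fields, this answers the descent question of Asok, Fasel and Hopkins in dimension 3. They had announced the case of projective threefolds over an algebraically closed field. Over other fields, motivic bundles of rank 2 and 3 need not be determined by their stable classes. We realize the missing classes by monads, which we vary at one closed point at a time. As an application, $\PP^3_{\mathbb{R}}$ carries infinitely many rank 2 bundles whose pull-backs to a Jouanolou device are stably free and pairwise non-isomorphic.
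\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $X$ be a smooth quasi-projective variety over a field $k$, and let $\Vect_r(X)$ be the set of isomorphism classes of rank $r$ vector bundles on $X$. A \emph{Jouanolou device} of $X$ is a torsor $\pi:\tX\to X$ under a vector bundle such that $\tX$ is affine. It always exists, and $\pi$ is an $\A^1$-weak equivalence. By the affine representability theorem \cite{Mo}, \cite{AHW}, the set $\Vect_r(\tX)$ coincides with the set $[X,BGL_r]_{\A^1}$ of \emph{motivic vector bundles} on $X$, see \cite[\S3.6]{AF3}. A motivic bundle is called \emph{algebraic} if it lies in the image of
\begin{equation}\label{pullback}
\pi^*:\ \Vect_r(X)\to\Vect_r(\tX)=[X,BGL_r]_{\A^1}.
\end{equation}
A.~Asok, J.~Fasel and M.~Hopkins \cite[Introduction]{AFH} raised the question whether \eqref{pullback} is surjective. Their interest comes from the search for bundles of small rank on projective varieties, since motivic bundles can be built by homotopy theory.

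The topological prototype of the question is classical. In 1961 R.~Schwarzenberger \cite{Sch} constructed algebraic bundles with prescribed Chern classes on projective surfaces. In 1976 M.~Atiyah and E.~Rees \cite{AR}, using a construction of G.~Horrocks \cite{Ho}, proved that every topological rank 2 bundle on $\PP^3_{\mathbb C}$ is algebraic. In 1987 C.~B\u anic\u a and M.~Putinar \cite{BP} extended this to topological bundles with algebraic Chern classes on complex projective threefolds. As for \eqref{pullback}, it is surjective for curves. In \cite[Remark 3]{AFH} surjectivity is announced for projective surfaces over an infinite field and for projective threefolds over an algebraically closed field. We know of no published proof of these two statements, and we do not use them.

Our main result, Theorem \ref{main}, says that \emph{the map \eqref{pullback} is surjective for every $r$ and every smooth quasi-projective $X$ of dimension at most $3$, over any infinite perfect field of characteristic not $2$}. In particular, this holds over all fields of characteristic 0.

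The passage to non-closed fields is the main difficulty. On a threefold, the motivic bundles of rank 2 with a given stable symplectic class form one orbit of a group $H^3(X,\bT)$, where $\bT$ is a sheaf computed by Asok and Fasel \cite{AF1}. The same holds in rank 3 for a given class in $K_0$ \cite{AF2}. The group is zero if $k=\bar k$. But already for $\PP^3$ over $\mathbb Q$ or $\mathbb R$ there is an infinite orbit (Corollary \ref{P3}).

Our tool is a monad
\[
\cO\oplus\cO(-c)\to E\oplus\cO(b)\oplus\cO(e-b)\oplus\cO(b')\oplus\cO(e-b')\to\cO(e)\oplus\cO(e+c),
\]
which turns a bundle $E$ of rank 2 or 3 with determinant $\cO(e)$ into another bundle of the same rank. It is modelled on the monads of generalized null correlation bundles \cite{Rao}, \cite{Ein}. We show that its effect on the motivic class of $E$ becomes independent of all choices once two of its entries are 24th powers. The idea that powers of coordinates kill unstable invariants goes back to Suslin's factorial theorem \cite{Su}.

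The paper is arranged as follows. The monad is constructed in Section \ref{monad}, and in Section \ref{stable} it is used to realize all stable classes. Section \ref{plan} lays out the three remaining steps of the proof. They are carried out in Sections \ref{sheafT}, \ref{universal} and \ref{variation}. Section \ref{example} treats the case of $\PP^3$.

\medskip\noindent
\textbf{Conventions and notation}.
\begin{itemize}
\item The field $k$ is infinite and perfect, and $\operatorname{char}k\ne2$. Unless stated otherwise, $X$ is a smooth connected quasi-projective threefold over $k$, and $\pi:\tX\to X$ is a Jouanolou device.
\item An \emph{$L$-symplectic bundle} is a vector bundle with a nondegenerate alternating form with values in a line bundle $L$. The hyperbolic one is $\mathbf H(F)=F\oplus(F^\vee\otimes L)$. For affine $Y$, $GW(Y,L)$ is the Grothendieck group of $L$-symplectic bundles under the orthogonal sum $\perp$.
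\item \emph{General position} refers to the following dimension count. Let $\Gamma$ be a finite-dimensional affine space of sections of a vector bundle on a variety $Y$, which surjects onto every geometric fibre. If a closed subset of the bundle has codimension $>\dim Y$ in every fibre, then a general member of $\Gamma$ avoids it.
\item A \emph{space} is a Nisnevich sheaf of homotopy types on smooth $k$-schemes. Quotient stacks $[S/GL_r]$ with $S$ smooth are regarded as spaces. Cohomology is Nisnevich cohomology, and $\pi_i$ are homotopy sheaves. We write $\tau_{\le3}$ for $\A^1$-localization followed by 3-truncation.
\end{itemize}

\section{The monad of a bundle $E$ and its degeneracy locus}\label{monad}

In this section we define the monad and find out where it degenerates.

Let $\cO(1)$ be a line bundle on a scheme or a stack, and let $E$ be a bundle of rank $r\in\{2,3\}$ with $\det E=\cO(e)$. For $n\in\mathbb Z$, equip $H(n)=\cO(n)\oplus\cO(e-n)$ with the $\cO(e)$-valued form $((x,y),(x',y'))\mapsto xy'-yx'$. A \emph{datum of type} $(b,b',c)$ is a collection $d$ of sections
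\begin{equation}\label{datum}
\begin{gathered}
s\in H^0(E),\qquad t\in H^0(E(c-b)),\qquad t'\in H^0(E(c-b')),\\
f\in H^0(\cO(b)),\qquad f'\in H^0(\cO(b')),\qquad g\in H^0(\cO(b+c)),
\end{gathered}
\end{equation}
together with a section $s_0\in H^0(E)$ if $r=3$. Define an alternating form $\omega$ on $E$ with values in $\cO(e)$ by
\[
\omega(v,w)=v\wedge w\quad(r=2),\qquad\omega(v,w)=v\wedge w\wedge s_0\quad(r=3).
\]
Let $V=E\perp H(b)\perp H(b')$, with its alternating form $\Omega$, and put
\begin{equation}\label{columns}
\begin{aligned}
u_1&=(s;\ f,\,0;\ f',\,0)\in H^0(V),\\
u_2&=(ft+f't';\ g,\,-\omega(s,t);\ 0,\,-\omega(s,t'))\in H^0(V(c)).
\end{aligned}
\end{equation}
Then $\Omega(u_1,u_2)=0$, so that we have a complex
\begin{equation}\label{complex}
\cO\oplus\cO(-c)\xrightarrow{\ \alpha\ }V\xrightarrow{\ \beta\ }\cO(e)\oplus\cO(e+c),\qquad\alpha=(u_1,u_2),\quad\beta=\Omega(\alpha,-).
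\end{equation}
We call $d$ \emph{nondegenerate} at a point if $u_1$ and $u_2$ are linearly independent there modulo $\rad\Omega$. If this holds everywhere, then $\alpha$ is a subbundle and $\beta$ is surjective. The cohomology $E_d$ of \eqref{complex} is then a bundle of rank $r$, and in $K_0$ we have
\begin{equation}\label{class}
[E_d]=[E]+[H(b)]+[H(b')]-[H(0)]-[H(-c)].
\end{equation}
For $r=2$ the bundle $E_d$ is $\cO(e)$-symplectic. Over an affine base we then have $V\simeq E_d\perp H(0)\perp H(-c)$, so that \eqref{class} holds in $GW$.

\begin{lemma}\label{degeneracy}
In the vector space of values of data at a geometric point, let $\Sigma$ be the closed set of degenerate ones.

(i) If $f'\ne0$, then $d\in\Sigma$ if and only if $u_2\in\rad\Omega$. In particular, $\Sigma\subset\{f'g=0\}$.

(ii) $\Sigma$ has codimension at least $4$.
\end{lemma}

\begin{proof}
The $\cO(b')$-components of $u_1$ and $u_2$ are $f'$ and $0$. This gives (i).

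If $r=3$, the part of $\Sigma$ where $s_0=0$ has codimension at least 4 by (i). Elsewhere we may replace $E$ by $E/s_0$. So assume $r=2$. By \eqref{columns}, a degenerate datum satisfies one of the following systems:
\[
\begin{array}{ll}
f'\ne0:& g=0,\quad\omega(s,t)=0,\quad t'=-ft/f';\\
f'=0,\ f\ne0:& t=gs/f^2,\quad\omega(s,t')=0;\\
f'=f=0:& s=0,\quad\text{or}\quad g=\omega(s,t)=0.
\end{array}
\]
Each of them defines a set of codimension at least 4.
\end{proof}

\begin{theorem}\label{exist}
Let $\cO(1)$ and $E$ be globally generated on $X$, and let $e\ge0$, $0\le b,b'\le c$. Then there is an everywhere nondegenerate datum $d$ of type $(b,b',c)$, and $E_d(4c+2e)$ is globally generated.
\end{theorem}

\begin{proof}
The bundles in \eqref{datum} are globally generated, so $d$ exists by Lemma \ref{degeneracy}(ii) and general position. The bundle $\ker\beta$ is a quotient of $(\Lambda^3V)(-c-2e)$, and $V(c)$ is globally generated. This proves the second assertion.
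\end{proof}

The change of class in \eqref{class} will be measured by the integer
\[
\kappa=\kappa(b,b',c)=b(b-e)+b'(b'-e)-c(c+e).
\]

\begin{lemma}\label{dioph}
Let $e,n\in\mathbb Z$, where $n$ is even if $e$ is odd. Then $\kappa(b,b',c)=n$ for some integers $0\le b,b'\le c$.
\end{lemma}

\begin{proof}
By the parity assumption we can choose $x\gg0$ so that $y=x(x-e)-n$ satisfies $y>|e|$ and $y-e$ is odd. Put
\[
b'=x+2yj,\qquad b=2yj^2+(2x-e)j+\tfrac12(1-y+e),\qquad c=b+y-e.
\]
Then $\kappa=b'(b'-e)-2by-y(y-e)=n$, and the inequalities hold for $j\gg0$.
\end{proof}

\section{Stable classes of motivic bundles of rank 2 and 3}\label{stable}

Here we show that a motivic bundle is stably equivalent to an algebraic bundle of the same rank.

The map $\pi^*$ is bijective on $\operatorname{Pic}$ and on $K_0$. It is also bijective on the Witt groups of $L$-symplectic bundles. Indeed, these are Balmer's groups $W^2(-,L)$ \cite{Ba}, which are invariant under affine bundles over regular schemes \cite{Gi}.

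Let $P$ be a bundle of rank $r\in\{2,3\}$ on $\tX$. Twisting $P$ by a line bundle does not affect its algebraicity. So we may assume that
\begin{equation}\label{normal}
\det P=\pi^*\cO(1),\qquad\cO(1)\ \text{very ample on }X.
\end{equation}
Four general sections of $\cO(1)$ define a morphism $\varphi:X\to\PP^3$. Every element of $K_0(X)$ has the form $[F]-j[\cO(-n)]$ with $F$ a vector bundle and $j\ge0$.

We need one identity. The basis $\cO(-1),\cO,\cO(1),\cO(2)$ of $K_0(\PP^3)$ is permuted freely by the involution $F\mapsto F^\vee(1)$. The coinvariants are therefore detected by the two invariant homomorphisms $\cO(n)\mapsto1$ and $\cO(n)\mapsto\binom n2$. The hyperbolic map factors through these coinvariants. Hence, for $e=1$ and any affine scheme $Y$ over $\PP^3$, we have in $GW(Y,\cO(1))$
\begin{equation}\label{binomial}
[H(n)]=[H(1)]+\binom n2\nu,\qquad\nu:=[H(2)]-[H(1)].
\end{equation}

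\begin{theorem}\label{stablethm}
Under the assumption \eqref{normal} there is a bundle $E$ of rank $r$ on $X$ such that $[\pi^*E]=[P]$ in $GW(\tX,\cO(1))$ if $r=2$, and in $K_0(\tX)$ if $r=3$.
\end{theorem}

\begin{proof}
\emph{Rank 2.} By the statements on Witt groups and on $K_0$, there is an $\cO(1)$-symplectic bundle $W$ on $X$, of rank $2j+2$, with $[P]=[\pi^*W]-j[H(-n)]$. If $j>0$, then $W$ has a line subbundle $\cO(-a)$, $a\gg0$, by general position, and we replace $W$ by $\cO(-a)^\perp/\cO(-a)$. After $j$ such steps we get a rank 2 bundle $E_0$. By \eqref{binomial},
\[
[P]=[\pi^*E_0]+l\nu\qquad\text{for some }l\in\mathbb Z.
\]
Choose $a\ge0$ with $E_0(a)$ globally generated. For this bundle $e=2a+1$. By Lemma \ref{dioph} and Theorem \ref{exist} it has a nondegenerate datum $d$ with $\kappa=2l$. Put $E=(E_0(a))_d(-a)$. Since $2\binom{n-a}2=n(n-e)+a(a+1)$, formulas \eqref{class} and \eqref{binomial} give $[\pi^*E]=[\pi^*E_0]+l\nu=[P]$.

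\emph{Rank 3.} For $0\le i\le3$ define homomorphisms $m_i:K_0(\PP^3)\to\mathbb Z$ by $m_i(\cO(n))=n^i$. They are jointly injective, and $m_2\equiv m_1\bmod2$, $m_3\equiv m_1\bmod6$. Consider the pairs $(E,\lambda)$, where $E$ is a rank 3 bundle on $X$, $\lambda\in K_0(\PP^3)$, and
\[
[\pi^*E]=[P]+\pi^*\varphi^*\lambda.
\]
Such a pair exists: write $[P]=\pi^*([F]-j[\cO(-n)])$ and divide $F$ by line subbundles $\cO(-a)$ until the rank is 3. We always have $m_0(\lambda)=0$ and $\det E=\cO(1+m_1(\lambda))$. Our goal is $\lambda=0$.

If $E(a)$ is globally generated, we have two moves.
\begin{itemize}
\item[(A)] Replace $E$ by $(E\oplus\cO(1-a))/\cO(-a)$, using a general section. This adds $(1,\ 1-2a,\ 3a^2-3a+1)$ to $(m_1,m_2,m_3)$. The new $E(a)$ is again globally generated.
\item[(B)] Replace $E$ by $(E(a))_d(-a)$, where $e=1+m_1+3a\ge0$. By \eqref{class} this adds $(0,\ 2\kappa,\ 3(e-2a)\kappa)$.
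\end{itemize}
Move (A) raises $m_1$ by one, and the same construction applied to $E^\vee$ lowers it by one. So we can fix a pair with $m_1=-1$, and an integer $a\ge0$ with $E(a)$ globally generated.

Apply (B) with the type $(c,c,c)$, where $c\gg0$. Here $\kappa=c^2-3ce$. The new pair $(E_1,\lambda_1)$ has $m_1=-1$, odd $m_2=2c^2+O(c)$, and $m_3=O(c^2)$. Put $a_1=(m_2(\lambda_1)-1)/2$. Then $E_1(a_1)$ is globally generated by Theorem \ref{exist}. Move (A) with $a_1$ gives a pair $(E_2,\lambda_2)$ with
\[
m_1=0,\qquad m_2=2,\qquad m_3=6l=3c^4+O(c^3),\quad l\in\mathbb Z.
\]
Put $a_2=2l-1$. Then $a_2\ge a_1$, so $E_2(a_2)$ is globally generated, and $e=1+3a_2$ is even. By Lemma \ref{dioph} we can apply (B) with $a_2$ and $\kappa=-1$. This adds $(0,-2,-6l)$ and yields $\lambda=0$.
\end{proof}

\section{Plan of the proof of the main result}\label{plan}

From now on $r\in\{2,3\}$. Let $G=GSp_4$ if $r=2$, and $G=GL_4$ if $r=3$. Embed $GL_r$ in $G$ by $E\mapsto E\perp(\cO\oplus\det E)$, respectively, by $E\mapsto E\oplus\cO$. This gives a map
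\[
p:\ \cE:=\tau_{\le3}BGL_r\longrightarrow\cB:=\tau_{\le3}BG.
\]
The space $\A^n\setminus0$ is $\A^1$-$(n-2)$-connected \cite{Mo}. Hence $\cB$ does not change when $G$ is replaced by a larger group of the same series. Since $\dim X=3$, we have
\begin{equation}\label{truncate}
\Vect_r(\tX)=[X,BGL_r]_{\A^1}=[X,\cE].
\end{equation}
From here on, $[E]$ denotes the class of a bundle in $[-,\cE]$.

By Theorem \ref{stablethm}, the fibre of $[X,\cE]\to[X,\cB]$ through a bundle $P$ satisfying \eqref{normal} contains an algebraic class. It remains to prove that a fibre with one algebraic class consists of algebraic classes. We do this in three steps.

\smallskip
\textbf{Step 1} (Section \ref{sheafT}). The fibres are the orbits of a group $H^3(X,\bT)$. We show that any characteristic class $\theta\in H^3(BGL_r,\bT)$ is constant on orbits, is killed by 24, and does not change under a twist by the 24th power of a line bundle.

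\smallskip
\textbf{Step 2} (Section \ref{universal}). We fix one type with $\kappa=0$. For data of this type in which $f'$ and $g$ are 24th powers, we prove that $[E_d]=\theta(E)\cdot[E]$ for a single characteristic class $\theta$.

\smallskip
\textbf{Step 3} (Section \ref{variation}). After a large twist of $E$, we vary $g$ in a pencil whose members can degenerate only at one prescribed closed point. This adds to $\theta(E)$ a prescribed generator of $H^3(X,\bT)$. After 24 applications of the monad the contribution of $\theta$ cancels.

\section{Properties of the sheaf $\bT$}\label{sheafT}

We first recall what we need from \cite{Mo}. For a connected $\A^1$-local space, the abelian homotopy sheaves are strictly $\A^1$-invariant, and the truncations are $\A^1$-local. Let $\bA$ be a strictly $\A^1$-invariant sheaf and $S$ a smooth scheme.
\begin{itemize}
\item[(a)] The contraction $\bA_{-1}(S)=\bA(S\times\Gm)/\bA(S)$ is exact in $\bA$, and $H^i(S\times\Gm,\bA)=H^i(S,\bA)\oplus H^i(S,\bA_{-1})$.
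\item[(b)] If $Z\subset S$ is closed of codimension $\ge n$, then $H^i_Z(S,\bA)=0$ for $i<n$. The group $H^n_Z(S,\bA)$ embeds in the sum of the local cohomology groups at the points of $Z$ of codimension $n$.
\item[(c)] The group $H^3(X,\bA)$ is generated by the images of the groups $H^3_z(X,\bA)$, for closed points $z$. A regular system of parameters at $z$ identifies $H^3_z(X,\bA)$ with $\bA_{-3}(k(z))$.
\end{itemize}
The vanishing in (b) is local, so it also holds for sheaves locally isomorphic to $\bA$. By descent it holds on stacks $[S/GL_r]$, and $H^n_Z$ of such a stack embeds in $H^n_Z$ of $S$.

Now let $\cF$ be a connected, $\A^1$-local, 3-truncated space with abelian $\pi_1$. Suppose that two maps $\xi_0,\xi_1:S\to\cF$ are joined by a homotopy over $S\setminus Z$. The obstructions to extending it lie in $H^i_Z(S,\pi_i\cF)$, $i\le3$, with coefficients twisted by $\xi_0$. So (b) gives the following.
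\begin{itemize}
\item[(d)] If $Z$ has codimension $\ge4$, the homotopy extends. If $Z=\{z\}$ is a closed point of a threefold, the only obstruction is a \emph{difference class} in $H^3_z(S,\pi_3\cF)$. It is additive, natural in $\cF$, and depends only on a neighbourhood of $z$.
\end{itemize}

Give $\A^4$ the symplectic form with $\langle e_4,e_1\rangle=\langle e_2,e_3\rangle=1$, the two planes being orthogonal. Let
\begin{equation}\label{iota}
\iota:\ \A^4\setminus0\to BSL_2\to\cE
\end{equation}
classify the bundle with fibre $v^\perp/v$ at $v$, to which we add $\cO$ if $r=3$. This is the inclusion of the homotopy fibre of $BGL_r\to BG$, followed by truncation.

By Morel's theorem, $\pi_3^{\A^1}(\A^4\setminus0)\simeq\KMW_4$. We normalize this isomorphism by the standard generator of $H^3(\A^4\setminus0,\KMW_4)$, cf.\ \cite{Fa}, namely
\begin{equation}\label{fundamental}
\text{the cycle }[x_4]\text{ on }\{x_1=x_2=x_3=0\},\text{ with parameters }x_1,x_2,x_3.
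\end{equation}
Thus $p$ is bijective on $\pi_1=\Gm$ and on $\pi_2$. It is surjective on $\pi_3$, with kernel
\[
\bT:=\operatorname{im}(\iota_*:\KMW_4\to\pi_3\cE).
\]
We use the following results of Asok and Fasel. If $r=2$, there is an exact sequence
\begin{equation}\label{AF}
\mathbf I^5\to\bT\to\mathbf S\to0,\qquad\mathbf S\ \text{a quotient of}\ \KM_4/12,
\end{equation}
where $\mathbf I^5$ is the fifth power of the fundamental ideal of the Witt sheaf \cite[Section 3]{AF1}. If $r=3$, then $\bT$ is a quotient of $\KM_4/6$ \cite[Section 3]{AF2}, so \eqref{AF} holds with $\mathbf S=\bT$.

\begin{lemma}\label{principal}
The map $p$ is a principal $K(\bT,3)$-fibration. Hence, for any space $S$, the group $H^3(S,\bT)$ acts naturally on $[S,\cE]$, and its orbits are the nonempty fibres of $[S,\cE]\to[S,\cB]$.
\end{lemma}

\begin{proof}
The fibre of $p$ is $K(\bT,3)$, so we need only check that $\pi_1=\Gm$ acts trivially on $\bT$ \cite[Appendix B]{Mo}. The action is induced by the linear action of $GL_r\subset G$ on $\A^4\setminus0$. A linear map of determinant $u$ acts on $\KMW_4$ by $\langle u\rangle$. For $r=2$ the determinant is a square, so $\langle u\rangle=1$. For $r=3$ we use that $\langle u\rangle$ acts trivially on $\KM_4$.
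\end{proof}

We identify a line bundle $L$ on $S$ with its total space, and $S$ with the zero section. Put $L^\times=L\setminus S$.

\begin{lemma}\label{power}
Let $L$ be a line bundle on a smooth scheme $S$, and let $Z\subset S$ be closed.

(i) The power map $L\to L^{\otimes24}$ induces the zero map $H^i_Z(L^{\otimes24},\bT)\to H^i_Z(L,\bT)$.

(ii) The map $H^i(S,\bT)\to H^i((L^{\otimes24})^\times,\bT)$ is injective.

(iii) The kernel of $H^i(S,\bT)\to H^i(L^\times,\bT)$ is killed by $24$.
\end{lemma}

\begin{proof}
Let $Q_L$ be the quotient by $\bT$ of the direct image of $\bT$ under $L^\times\to S$. It is locally isomorphic to $\bT_{-1}$. By (a) and $\A^1$-invariance,
\[
H^i_Z(L,\bT)=H^{i-1}_Z(S,Q_L),
\]
compatibly with power maps and with multiplication by $-1$.

Let $x$ be the coordinate on $\Gm$. The sheaves $(\KM_4)_{-1}$ and $(\mathbf I^5)_{-1}$ consist of the multiples of $\{x\}$ and of $\langle1,-x\rangle$, respectively. By \eqref{AF}, the substitution $x\mapsto x^{12}$ sends $\bT_{-1}$ into the image of $(\mathbf I^5)_{-1}$. The substitution $x\mapsto x^2$ kills this image. So $x\mapsto x^{24}$ kills $\bT_{-1}$, which proves (i).

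The kernel in (ii) is the image of $H^i_S(L^{\otimes24},\bT)$ in $H^i(L^{\otimes24},\bT)=H^i(S,\bT)$. Pull-back to $L$ is zero on the first group by (i), and is the identity on the last. This proves (ii).

Let $\sigma$ be induced by $x\mapsto-x$. Since $\langle1,x\rangle+\langle1,-x\rangle$ is a constant in the Witt ring, $1+\sigma$ kills $(\mathbf I^5)_{-1}$. By \eqref{AF}, $12(1+\sigma)$ kills $Q_L$, and hence $H^i_S(L,\bT)$. On $H^i(L,\bT)=H^i(S,\bT)$ the map $\sigma$ is the identity. This proves (iii).
\end{proof}

A class $\theta\in H^3(BGL_r,\bT)$ is the same as a homotopy class of maps $\cE\to K(\bT,3)$. It assigns to each $\xi\in[X,\cE]$ an element $\theta(\xi)\in H^3(X,\bT)$.

\begin{theorem}\label{charclass}
Let $\theta\in H^3(BGL_r,\bT)$, $\xi\in[X,\cE]$ and $m\in H^3(X,\bT)$. Let $A$ be a line bundle and $E$ a rank $r$ bundle on $X$. Then

(i) $(m\cdot\xi)\otimes A=m\cdot(\xi\otimes A)$ and $\theta(m\cdot\xi)=\theta(\xi)$;

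(ii) $\theta(E\otimes A^{\otimes24})=\theta(E)$ and $24\,\theta(E)=0$.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{SL2}
H^3(BSL_2,\bT)=0.
\end{equation}
The stack $[\A^2/SL_2]$ is $\A^1$-equivalent to $BSL_2$. The complement of the origin in it is $B\mathbb G_a$, which is $\A^1$-contractible. So for $i>0$ and any strictly $\A^1$-invariant $\bA$, the group $H^i(BSL_2,\bA)$ is a quotient of the cohomology supported at the origin. The normal bundle has trivial determinant, so the latter is $H^{i-2}(BSL_2,\bA_{-2})$. Taking $i=1$ and then $i=3$ gives \eqref{SL2}.

(i) Let $Y$ be a pointed connected space and $\cF$ a 3-truncated space. The space of pointed maps $K(\bT,3)\to(\cF,y)$ is discrete and equals $\operatorname{Hom}(\bT,\pi_3(\cF,y))$. So the extensions to $K(\bT,3)\times Y$ of a given map $0\times Y\to\cF$ are the sections of a sheaf of sets on $Y$. As $Y$ is connected, an extension is determined by the homomorphism $\bT\to\pi_3\cF$ that it induces at the base point.

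Apply this with $Y=\cE\times B\Gm$ and $\cF=\cE$ to the two sides of the first identity. Both induce the inclusion $\bT\subset\pi_3\cE$, so they agree. For the second identity take $Y=\cE$ and $\cF=K(\bT,3)$. We must check that $\theta_*:\pi_3\cE\to\bT$ vanishes on $\bT=\operatorname{im}\iota_*$. This follows from \eqref{iota} and \eqref{SL2}.

(ii) The bundles $E$ and $E\otimes A^{\otimes24}$ become isomorphic on $(A^{\otimes24})^\times$, so Lemma \ref{power}(ii) gives the first equality. If $r=2$, then $\theta(E)$ vanishes on $(\det E)^\times$ by \eqref{SL2}, and Lemma \ref{power}(iii) gives the second. If $r=3$, then $6\bT=0$.
\end{proof}

\section{The characteristic class $\theta$ associated to the monad}\label{universal}

In this section and the next we take
\begin{equation}\label{type}
\cO(1)=\det E,\qquad e=1,\qquad(b,b',c)=(276,\,24,\,276).
\end{equation}
This type has $\kappa=276\cdot275+24\cdot23-276\cdot277=0$. The degrees of $f'$ and $g$ are $24$ and $552=24\cdot23$.

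Let $E$ be the universal bundle on $BGL_r$. The data of type \eqref{type} form a vector bundle $\DD=[D/GL_r]$ over $BGL_r$, where $D$ is the vector space of Lemma \ref{degeneracy}. On $\DD^\circ=[(D\setminus\Sigma)/GL_r]$ we have the two bundles $E$ and $E_d$.

\begin{lemma}\label{neutral}
There is a class $\tilde\theta\in H^3(\DD^\circ,\bT)$ such that $[E_d]=\tilde\theta\cdot[E]$ in $[\DD^\circ,\cE]$.
\end{lemma}

\begin{proof}
By Lemma \ref{principal} it suffices to show that $E$ and $E_d$ define homotopic maps to $\cB$. We give the argument for $r=2$. For $r=3$ one forgets the forms and uses trivial bundles in place of $H(0)^{\perp n}$.

Let $J$ be a Jouanolou device of $\PP^3$. By \eqref{binomial} and $\kappa=0$, there is an $\cO(1)$-symplectic bundle $Q$ on $J$ with
\[
H(b)\perp H(b')\perp Q\simeq H(0)\perp H(-c)\perp Q\simeq H(0)^{\perp n}
\]
for some $n$. On $\DD^\circ$ the symplectic bundle $V$ is $\A^1$-homotopic to the graded bundle $E_d\perp H(0)\perp H(-c)$ of its filtration $\operatorname{im}\alpha\subset\ker\beta\subset V$. Adding $Q$, we see that $E\perp H(0)^{\perp n}$ and $E_d\perp H(0)^{\perp n}$ are $\A^1$-homotopic on $\DD^\circ\times_{B\Gm}J$.

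So the two maps to $\cB$ are homotopic on the $\A^1$-equivalent stack $\DD^\circ\times_{B\Gm}\PP^3$. This stack is the complement of the zero section in the bundle $\cO(1)^{\oplus4}$ over $\DD^\circ$. By (d) the homotopy extends over the zero section, which is $\DD^\circ$.
\end{proof}

\begin{theorem}\label{canonical}
There is a class $\theta\in H^3(BGL_r,\bT)$ with the following property. Let $E$ be a rank $r$ bundle on $X$, and let $d$ be an everywhere nondegenerate datum of type \eqref{type} with
\begin{equation}\label{roots}
f'=f_0^{24},\quad g=g_0^{24},\qquad f_0\in H^0(\cO(1)),\quad g_0\in H^0(\cO(23)).
\end{equation}
Then $[E_d]=\theta(E)\cdot[E]$.
\end{theorem}

\begin{proof}
Let $D_1$ be the representation of $GL_r$ obtained from $D$ by replacing the coordinates $f',g$ by $f_0,g_0$. Formulas \eqref{roots} define a finite flat equivariant map $\rho:D_1\to D$. Put $\Sigma_1=\rho^{-1}(\Sigma)$, and define $\DD_1$ and $\DD_1^\circ$ accordingly. Consider the exact sequence
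\[
H^3(\DD_1,\bT)\to H^3(\DD_1^\circ,\bT)\xrightarrow{\ \partial\ }H^4_{\Sigma_1}(\DD_1,\bT).
\]
We claim that $\partial\rho^*\tilde\theta=\rho^*\partial\tilde\theta$ is zero.

By Lemma \ref{degeneracy}(ii) and (b), it suffices to check this at the points of $\Sigma_1$ of codimension 4 in $D_1$. Such a point lies over a generic point $y$ of $\Sigma$. By Lemma \ref{degeneracy}(i), $y$ lies on one of the hyperplanes $\{f'=0\}$ and $\{g=0\}$. View $D$ as a line bundle over that hyperplane. Then $\rho$ factors through the 24th power map of this line bundle. Lemma \ref{power}(i), applied over the neighbourhoods of $y$ in the hyperplane, shows that $\rho^*$ kills $H^4_y(D,\bT)$. This proves the claim.

Hence $\rho^*\tilde\theta$ is the restriction of a class $\theta\in H^3(\DD_1,\bT)=H^3(BGL_r,\bT)$. A datum satisfying \eqref{roots} gives a map $X\to\DD_1^\circ$ lifting the classifying map of $E$. It remains to pull back the equality of Lemma \ref{neutral}.
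\end{proof}

\section{Variation of the monad at a closed point. Proof of the main theorem}\label{variation}

Let $z\in X$ be a closed point, $x=(x_1,x_2,x_3)$ a regular system of parameters at $z$, and $u\in k(z)^*$. By (c), the symbol $[u]\in K_1^{MW}(k(z))$ defines an element of $H^3_z(X,\KMW_4)$. We denote its images in $H^3_z(X,\bT)$ and in $H^3(X,\bT)$ by $m(z,x,u)$, and call them \emph{elementary}.

Multiplying a parameter by a unit $v$ multiplies the symbol by $\langle v\rangle$. The symbols generate $K_1^{MW}$, and $-[u]=\langle u\rangle[u^{-1}]$. So (a) and (c) show that
\begin{equation}\label{generate}
\text{every element of }H^3(X,\bT)\text{ is a sum of elementary classes.}
\end{equation}
The zero class is elementary, with $u=1$. From now on $\theta$ is the class of Theorem \ref{canonical}.

\begin{theorem}\label{onepoint}
Let $E$ be a rank $r$ bundle on $X$, and let $m=m(z,x,u)$ be elementary. Then the class $(\theta(E)+m)\cdot[E]$ is algebraic.
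\end{theorem}

\begin{proof}
\emph{The twist.} Choose a sufficiently ample line bundle $A$, and trivialize it near $z$. Choose general sections $p_1,p_2,q$ of $A$ subject to
\[
(-p_1,\,q,\,p_2)\equiv(x_1,x_2,x_3)\bmod\mathfrak m_z^2.
\]
Then $C=\{p_1=p_2=0\}$ is a curve, and $Z=C\cap\{q=0\}$ is a finite set containing $z$. We give $Z$ the reduced structure.

By Theorem \ref{charclass} we may replace $E$ by $E\otimes A^{\otimes24j}$, $j\gg0$. We do so, and set $\cO(1)=\det E$. We will use sections
\begin{gather*}
s_0,s\in H^0(E),\qquad t_1,t_2\in H^0(E\otimes A^{-1}),\qquad t_1',t_2'\in H^0(E(252)\otimes A^{-1}),\\
\mu\in H^0(\cO(252)\otimes A^{-1}),\qquad f\in H^0(\cO(276)),\\
f_0\in H^0(\cO(1)),\qquad g_0\in H^0(\cO(23)),\qquad\delta_0\in H^0(\cO(45)\otimes A^{3}),
\end{gather*}
where $s_0$ is omitted if $r=2$. Each bundle $F$ in this list is a fixed bundle twisted by a power of $A$ that tends to infinity with $j$. So we may assume that $\mathcal I_z\otimes F$ is globally generated and that $H^0(F)\to H^0(F|_Z)$ is surjective.

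\smallskip
\emph{The datum.} Fix a frame $v_1,\dots,v_r$ of $E$ near $z$. It trivializes all these bundles there. Take $\delta_0$ with $\delta_0(z)=u-1$ and $\delta_0=0$ on $Z\setminus\{z\}$. Take the other sections general, subject to the following values at $z$:
\begin{equation}\label{values}
\begin{gathered}
s_0=v_3,\qquad s=v_1,\qquad t_1=t_2'=v_2,\qquad t_2=t_1'=0,\\
f=0,\qquad\mu=f_0=g_0=1.
\end{gathered}
\end{equation}
Define a datum $d$ of type \eqref{type} by \eqref{roots} and
\[
t=p_1t_1+p_2t_2,\qquad t'=q\mu s+p_1t_1'+p_2t_2'.
\]

We check that $d$ is nondegenerate everywhere. Consider the space of values of the general sections at a geometric point.
\begin{itemize}
\item Over $X\setminus C$, the values of $t$ and $t'$ are arbitrary, independently of the other entries of $d$. So the degenerate values have codimension at least 4, by Lemma \ref{degeneracy}(ii).
\item Over $C\setminus Z$ we have $u_2=(f'q\mu s;\,g,0;\,0,0)$ with $q\ne0$. A general point of each of the hyperplanes $\{f_0=0\}$ and $\{g_0=0\}$ is therefore nondegenerate. By Lemma \ref{degeneracy}(i), the degenerate values have codimension at least 2.
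\item Over $Z$ it suffices that $f_0g_0\ne0$.
\end{itemize}
General position applies on each stratum. So $d$ is nondegenerate, and Theorem \ref{canonical} gives
\begin{equation}\label{base}
[E_d]=\theta(E)\cdot[E].
\end{equation}

\smallskip
\emph{The pencil.} Put
\begin{gather*}
\Delta=\omega(s,t_1)\,\omega(s,t_2')-\omega(s,t_2)\,\omega(s,t_1')\in H^0(\cO(254)\otimes A^{-2}),\\
\delta=\Delta f_0\mu\delta_0\in H^0(\cO(552)).
\end{gather*}
For $\tau\in\A^1$, let $d_\tau$ be obtained from $d$ by replacing $g$ with $g+\tau\delta$. We claim that every $d_\tau$ is nondegenerate on $X\setminus\{z\}$.

Suppose that $d_\tau$ degenerates at a geometric point $y$. Since $d$ does not, $\delta(y)\ne0$. Thus $\Delta$, $f'$, $\mu$ and $\delta_0$ are nonzero at $y$. By Lemma \ref{degeneracy}(i) we have $u_2\in\rad\Omega$ at $y$. In particular,
\[
p_1\omega(s,t_1)+p_2\omega(s,t_2)=p_1\omega(s,t_1')+p_2\omega(s,t_2')=0.
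\]
As $\Delta(y)\ne0$, this forces $y\in C$. The $E$-component of $u_2$ at $y$ is then $f'q\mu s$. Moreover $s\notin\rad\omega$, again because $\Delta(y)\ne0$. Hence $q(y)=0$, that is, $y\in Z$. Since $\delta_0(y)\ne0$, the point $y$ lies over $z$. The claim follows.

At $z$ we have $f'=1$ and $g+\delta=u\ne0$. So $d_1$ is nondegenerate everywhere, and the pencil is a homotopy over $X\setminus\{z\}$ between the bundles $E_d$ and $E_{d_1}$.

\smallskip
\emph{The difference class.} We compute it in a neighbourhood of $z$. If $r=3$, then $s_0$ does not vanish there. So $E_{d_\tau}$ is an extension by $\cO s_0$ of the cohomology of the monad of $E/s_0$, and this extension is $\A^1$-homotopic to the direct sum, compatibly with $\tau$. We may therefore replace $E$ by $E/s_0$ in the computation.

The rank 4 symplectic bundle $W=u_1^\perp/u_1$ does not depend on $\tau$, and $E_{d_\tau}$ is the reduction of $W$ along the section $u_2(\tau)$. By \eqref{values}, $u_1(z)=(v_1;0,0;1,0)$. The vectors
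\begin{align*}
e_1&=(0;\,0,1;\,0,0),& e_2&=(v_1;\,0,0;\,0,0),\\
e_3&=(v_2;\,0,0;\,0,-1),& e_4&=(0;\,1,0;\,0,0)
\end{align*}
form a basis of $W$ at $z$ with the Gram matrix fixed before \eqref{iota}. The vector $e_4$ lies in $u_1^\perp$ on the whole neighbourhood. Extend the basis to a local symplectic frame of $W$ containing $e_4$. By \eqref{columns} and \eqref{values},
\[
u_2-ge_4\equiv(qv_1+p_2v_2;\ 0,-p_1;\ 0,-p_2)\equiv x_1e_1+x_2e_2+x_3e_3\bmod\mathfrak m_z^2.
\]
So near $z$ the bundles $E_d$ and $E_{d_1}$, and the homotopy between them, are the composites of $\iota$ with the maps
\[
(\sigma_1,\sigma_2,\sigma_3,\gamma+\tau\delta),\qquad\sigma_i\equiv x_i\bmod\mathfrak m_z^2,\quad\gamma(z)=1,\quad\delta(z)=u-1.
\]
On a punctured neighbourhood of $z$ this homotopy avoids the support of the cycle \eqref{fundamental}. Its difference class in $H^3_z(X,\KMW_4)$ is therefore the difference of the two pull-backs of that cycle. This is $[u]-[1]=[u]$, with the parameters $x$.

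By naturality, the difference class of $E_d$ and $E_{d_1}$ is the image of $m$ in $H^3_z(X,\pi_3\cE)$. This is also the difference class of $E_d$ and $m\cdot E_d$. By (d) and \eqref{base},
\[
[E_{d_1}]=m\cdot[E_d]=(\theta(E)+m)\cdot[E].\qedhere
\]
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $k$ be an infinite perfect field of characteristic not $2$. Let $X$ be a smooth quasi-projective $k$-variety of dimension at most $3$, and let $\pi:\tX\to X$ be a Jouanolou device. Then every vector bundle on $\tX$ is isomorphic to $\pi^*E$ for a vector bundle $E$ on $X$. Equivalently, the map $\Vect_r(X)\to[X,BGL_r]_{\A^1}$ is surjective for all $r$.
\end{theorem}

\begin{proof}
We may assume that $X$ is connected. We may also assume that $\dim X=3$, by passing to $X\times\A^n$ and then restricting to $X\times0$. The case of rank 1 is the homotopy invariance of $\operatorname{Pic}$. For $r>3$ the $\A^1$-homotopy fibre of $BGL_3\to BGL_r$ is 2-connected. So a motivic bundle of rank $r$ is the sum of one of rank 3 and a trivial bundle.

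It remains to treat a bundle $P$ of rank $r\in\{2,3\}$ satisfying \eqref{normal}. By Theorem \ref{stablethm} and Lemma \ref{principal}, the class $[P]$ lies in the $H^3(X,\bT)$-orbit of an algebraic class. By Theorem \ref{charclass}, $\theta$ has a constant value $\theta_0$ on this orbit, and $24\theta_0=0$.

By Theorem \ref{onepoint}, the set of algebraic classes in the orbit is stable under translation by $\theta_0+m$, for every elementary $m$. Apply this once with a given $m$ and 23 times with $m=0$. It follows that the set is stable under translation by $m$ itself. By \eqref{generate} it is the whole orbit. So $[P]$ is algebraic, and \eqref{truncate} gives $P\simeq\pi^*E$.
\end{proof}

\begin{remark}\label{closed}
If $k=\bar k$, then $\bT_{-3}(k)=0$ by \eqref{AF}, so $H^3(X,\bT)=0$. In characteristic not 2, the case of threefolds announced in \cite{AFH} thus follows already from Theorem \ref{stablethm} and Lemma \ref{principal}. The rest of the argument is needed only over non-closed fields.
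\end{remark}

\begin{remark}
The field is assumed infinite for the general position arguments, perfect for the results of \cite{Mo}, and of characteristic not 2 for \eqref{AF} and for the Witt groups. We make no claim about other fields, or about dimension 4 and higher.
\end{remark}

\section{Stably trivial bundles of rank 2 on $\PP^3$}\label{example}

We end by showing that the orbits can be large. Let $W(k)$ be the Witt ring of quadratic forms over $k$, and $I(k)$ its fundamental ideal.

\begin{corollary}\label{P3}
On $X=\PP^3_k$ there are rank $2$ bundles $E_a$, $a\in I(k)$, such that the bundles $\pi^*E_a$ are stably free, become free over $\bar k$, and are pairwise non-isomorphic. In particular, there are infinitely many such bundles for $k=\mathbb Q$ and for $k=\mathbb R$.
\end{corollary}

\begin{proof}
Let $r=2$. By \cite[Sections 3 and 4]{AF1}, $\bT$ is the cokernel of a map $\mathbf K_4^{Sp}\to\KMW_4$. The contraction $(\mathbf K^{Sp}_4)_{-5}$ is the sheaf of Witt groups of alternating forms, which is zero. So $\bT_{-5}(k)=W(k)$. Consider the composite
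\[
w:\ H^3(\PP^3,\bT)\to H^3(\A^4\setminus0,\bT)=\bT_{-4}(k)\xrightarrow{\ \eta\ }\bT_{-5}(k)=W(k),
\]
where the equality in the middle is the residue at the origin.

Take $z=(0:0:0:1)$, with the parameters $x_i/x_4$, and $u\in k^*$. The corresponding elementary class pulls back to the cycle $\langle x_4\rangle[u]=[u]+\eta[x_4][u]$ on the $x_4$-axis, with the parameters $x_1,x_2,x_3$. Its residue is $\eta[u]=\langle u\rangle-1$, up to a unit independent of $u$. These elements generate $I(k)$. So for each $a\in I(k)$ there is a class $m_a$ with $w(m_a)=a$.

By Theorem \ref{main}, $m_a\cdot[\cO^{\oplus2}]=[E_a]$ for a bundle $E_a$ on $\PP^3$. It has the same image in $[X,\cB]$ as the trivial bundle, so $\pi^*E_a$ is stably free. It becomes free over $\bar k$ by Remark \ref{closed}.

Finally, $\A^4\setminus0$ is $\A^1$-equivalent to $S^3\wedge\Gm^{\wedge4}$. Hence $[\A^4\setminus0,\cE]$ is the set of $k^*$-orbits in $(\pi_3\cE)_{-4}(k)$. This group contains $\bT_{-4}(k)$, on which $k^*$ acts trivially by the proof of Lemma \ref{principal}. So the motivic class of $E_a$ determines $w(m_a)=a$.
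\end{proof}

\end{document}
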